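# Derivation of the wave kinetic equation for large kinetic times

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the cubic Schrödinger equation on a flat torus of dimension $d\ge3$, with Gaussian data at frequencies $O(L)$ and kinetic time $T_{\rm kin}=L^\kappa$. For $0<\kappa<d-2$ and almost every torus, we derive the wave kinetic equation up to time $\delta T_{\rm kin}$, with $\delta$ independent of $L$. On the square torus we show that the spectrum already changes by order one at time $\sqrt{T_{\rm kin}}$. The proof bounds the derivative of the solution with respect to the Gaussian data. It uses Feynman diagrams only at fixed order.

## 1. Introduction

Let $H$ be a positive definite symmetric matrix, $\Delta_H=\nabla\cdot H\nabla$ and $Q(k)=Hk\cdot k$. On $\mathbb T^d=\mathbb R^d/2\pi\mathbb Z^d$ consider
$$i\partial_tu+\Delta_Hu=\lambda^2|u|^2u,\qquad u(0,x)=L^{-d/2}\sum_{k\in\mathbb Z^d}A(k/L)g_ke^{ik\cdot x}.\tag{1.1}$$
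Here $A\in C_c^\infty(\mathbb R^d)$, and the $g_k$ are independent standard complex Gaussians. A general $H$ describes a general flat torus, and $H=\mathrm{Id}$ is the square torus. Write
$$u=\sum_k\hat u_ke^{ik\cdot x},\qquad I_k=L^d|\hat u_k|^2,\qquad T_{\rm kin}=L^2/\lambda^4=L^\kappa .$$
The wave kinetic equation is $\partial_\tau n=\mathcal C(n)$ with $n(0)=n_0:=|A|^2$, where
$$\mathcal C(n)(\xi)=4\pi\int\delta(2Hp\cdot q)\,\big(n_1n_2n_3+nn_1n_3-nn_2n_3-nn_1n_2\big)\,dp\,dq.\tag{1.2}$$
The factors $n,n_1,n_2,n_3$ are the values at $\xi,\ \xi+p,\ \xi+p+q,\ \xi+q$.

### Previous results

After the work of Buckmaster, Germain, Hani and Shatah [BGHS2], Collot and Germain [CG1] treated $d\ge2$ and $\lambda=L^\gamma$ with $0<\gamma<\frac12$, that is, $\kappa=2-4\gamma\in(0,2)$. They proved existence up to time $1$ and verified the first-order kinetic prediction for $t\le L^{-\varepsilon}$. Deng and Hani [DH1] obtained related results independently. The best later results are the following.

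* **$-2<\kappa\le0$.** For $d\ge3$, Deng and Hani derived the kinetic equation up to $\delta T_{\rm kin}$ [DH2, DH3], and then over its whole lifespan [DH4]. The case $\kappa=0$ needs a generic torus. They identify $\kappa<d-2$ as the admissible range for generic tori, and note that new ideas seem to be needed for $\kappa>0$ [DH2, §1.2.3]. (Their scaling exponent is $1+\kappa/2$.)
* **$0<\kappa<d-2$, generic $H$.** Collot and Germain [CG2] proved existence up to $L^{-\varepsilon}T_{\rm kin}$ for almost every $H$ near the identity. They left the kinetic limit open.
* **$\kappa>0$, square torus.** Existence is known up to $L^{-\varepsilon}\sqrt{T_{\rm kin}}$ [DH1, DNY]. Lower bounds on single diagrams in [CG2] suggest that energy transfer starts at $\sqrt{T_{\rm kin}}$.

### New results

**Theorem 1.** Let $d\ge3$ and $0<\kappa<d-2$. For almost every $H$ and every $A$, there are $\delta>0$ and, for large $L$, events $\mathcal E_L$ of probability at least $1-e^{-\log^2L}$ with the following properties.

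1. On $\mathcal E_L$, equation (1.1) has a smooth solution on $[0,\delta T_{\rm kin}]$.
2. Let $n$ solve the kinetic equation, and put $e_k(\tau)=\mathbb E[1_{\mathcal E_L}I_k(\tau T_{\rm kin})]-n(\tau,k/L)$. Then
$$\lim_{L\to\infty}\ \sup_{0\le\tau\le\delta}\Big(\sup_k|e_k(\tau)|+L^{-d}\sum_k|e_k(\tau)|\Big)=0 .$$
3. For $t\le\delta T_{\rm kin}$ and real $\varphi\in\ell^2$, $\operatorname{Var}\big(1_{\mathcal E_L}\sum_k\varphi_kI_k(t)\big)\le C\sum_k\varphi_k^2$.

**Theorem 2.** Let $d\ge3$, $\kappa>0$ and $H=\mathrm{Id}$. There are $\delta,C>0$ and, for large $L$, events $\mathcal E_L$ of probability at least $1-e^{-\log^2L}$ on which (1.1) has a smooth solution on $[0,\delta\sqrt{T_{\rm kin}}]$. For $0\le\tau\le\delta$,
$$\limsup_{L\to\infty}\ \sup_k\Big|\mathbb E\big[1_{\mathcal E_L}I_k(\tau\sqrt{T_{\rm kin}})\big]-n_0(k/L)-\frac{\zeta(d-1)}{\pi\zeta(d)}\,\tau^2\,\mathcal C(n_0)(k/L)\Big|\le C\tau^3 .$$

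Theorem 1 reaches the kinetic time in the whole remaining admissible range. It includes every $\gamma\in(0,\frac12)$ when $d\ge4$, and every $\gamma\in(\frac14,\frac12)$ when $d=3$.

Theorem 2 concerns the torus of [CG1] and removes the loss $L^{-\varepsilon}$. It also shows that part 2 of Theorem 1 is false on the square torus whenever $\mathcal C(n_0)\not\equiv0$. So some hypothesis on $H$ is necessary.

We do not treat $d=2$ or large multiples of $T_{\rm kin}$, and we give no rate of convergence.

### Method

We measure a random vector by the operator norm of its derivative in $g$. An inequality of Pisier reduces the nonlinear estimates in this norm to a few Gaussian matrix bounds, which we prove without logarithmic loss (§§3–4). Davie's argument from rough path theory then bounds the Dyson series geometrically (§5). Section 6 constructs the solution, §7 identifies the limit, and §8 treats the square torus.

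## 2. Notation and counting

Until §8, let $T=T_{\rm kin}$ and $0<\kappa<d-2$. Put $\tau=t/T$ and $\sigma=T\lambda^2L^{-d}$, so that $\sigma^2=TL^{2-2d}$. Set
$$a_k=L^{d/2}\hat u_k\exp\Big(itQ(k)+2it\lambda^2\sum_j|\hat u_j|^2\Big).$$
By conservation of mass, (1.1) becomes $\partial_\tau a=\mathcal N_\tau(a,a,a)$. Here $\mathcal N_\tau=\mathcal N[e^{i\tau\omega}]$ and
$$\mathcal N[f](X,Y,Z)_k=-i\sigma\sum_{p,q}\eta\,f(\omega)\,X_{k+p}\overline{Y_{k+p+q}}Z_{k+q},$$
$$\omega=2THp\cdot q,\qquad\eta=1-1_{p=0}-1_{q=0}.$$

We picture an interaction as a *vertex* with four *legs*. The legs have frequencies $k,k+p,k+p+q,k+q$ and *charges* $-,+,-,+$. Conjugating a vertex reverses its charges and the sign of $\omega$. We often use the following fact.

**(D)** If $\eta\ne0$ and two legs of opposite charge have equal frequencies, then all four frequencies are equal.

Fix
$$h_0=(\log L)^{-20},\qquad N=\lceil\log^{30}L\rceil,\qquad P=2N^2.$$
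Constants may depend on $d,\kappa,H,A$. A quantity is *small* if it is $O(L^{-c})$ for some $c>0$. A *block* is a ball of radius $O(L)$ whose centre is $O(N^3L)$. A *bump* is a translate of $\psi(\cdot/L)$, with $\psi$ in a bounded subset of $C_c^\infty$.

For a function $f$ on $\mathbb R^n$, let $\|f\|_r$ be the $\ell^r$ norm of the numbers $\sup_{j+[0,1]^n}|f|$, over $j\in\mathbb Z^n$ with $|j|_\infty\le L^{\kappa+3}$. This range contains all values of $\omega$ that occur on blocks. For $0\le s<t\le1$ put
$$\phi_n(\omega)=\int_{s<\tau_1<\dots<\tau_n<t}e^{i\sum\tau_j\omega_j}\,d\tau_1\cdots d\tau_n .$$
Then
$$\|\phi_n\|_2\lesssim_n(t-s)^{n/2},\qquad\|\phi_n\|_1\lesssim_n\log^{n+1}L.\tag{2.1}$$
The first bound follows from Sobolev's inequality on unit cubes and Plancherel. For the second, the resolvent identity [CG1, Lemma 4.2] gives
$$|\phi_n|\lesssim\int_{\mathbb R}\prod_{i=0}^n\langle\alpha+\omega_{i+1}+\dots+\omega_n\rangle^{-1}d\alpha ,$$
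and we sum over $\omega_1,\omega_2,\dots$ in turn.

The next lemma is the only use of genericity. Counting estimates of this kind, without the power gain in (c), appear in [CG2].

**Lemma 3.** For almost every $H$ the following hold.

**(a)** There is an even function $\vartheta(\tau)=TL^2\langle TL^2\tau\rangle^{-d}+\vartheta_1(\tau)$, with $\vartheta_1\ge0$ and $\int_{-1}^1\vartheta_1$ small, such that
$$\sigma^2\Big|\sum_{p,q}\eta^2\psi(p)\psi'(q)e^{i(\theta\cdot p+\theta'\cdot q+\tau\omega)}\Big|\lesssim\vartheta(\tau)$$
for all bumps $\psi,\psi'$, all $\theta,\theta'\in\mathbb R^d$ and all $|\tau|\le1$.

**(b)** Confine the legs of a vertex to blocks, and $\omega$ to a unit interval. If one frequency is prescribed, there are $O(\sigma^{-2})$ configurations.

**(c)** If two frequencies are prescribed, there are $O(L^{-c}\sigma^{-1})$ configurations, unless the two are equal and of opposite charge. By (D), this exception disappears if we require $\eta\ne0$.

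**(d)** If $t-s\to h$, the measures $\sigma^2\sum\eta^2|\phi_1(\omega)|^2\delta_{(p/L,q/L)}$ converge vaguely to $2\pi h\,\delta(2Hp\cdot q)\,dp\,dq$.

*Proof.* Choose $H$ uniformly in a compact ball of positive definite matrices. For $p\ne0$, the vector $Hp/|p|$ has length comparable to $1$ and a uniformly bounded density. In this proof $\|\cdot\|$ is the distance to $2\pi\mathbb Z^d$. Let
$$Z(u)=\#\{p:\ |p|\le L,\ \|2uHp\|\le1/L\}.$$
Suppose $|p-p'|\le L$, and $2uHp$ and $2uHp'$ are within $1/L$ of each other modulo $2\pi$. Then $p-p'$ is counted by $Z(u)$. By covering, for any ball $B$ of radius $O(L)$,
$$\sum_{p\in B}\langle L\|2uHp+\theta'\|\rangle^{-d-1}\lesssim Z(u).\tag{2.2}$$
For the same reason, doubling $L$ changes $Z$ by a bounded factor.

(a) Summation by parts in $q$ and (2.2) bound the left side by $C\sigma^2L^dZ(T\tau)$. The terms with $\eta=0$ are harmless because $Z\ge1$.

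For $|u|\le c_0/L$ there is no reduction modulo $2\pi$, so $Z(u)\lesssim L^d\langle L^2u\rangle^{-d}$. For larger $|u|$,
$$\mathbb E_HZ(u)\lesssim1+L^{-d}\sum_{0<|p|\le L}\big(1+|up|^{-d}\big)\lesssim1+|Lu|^{-d}\log L.$$
By Borel–Cantelli along dyadic $L$, almost surely $\int_{c_0/L}^TZ\lesssim T\log^2L$. Hence $\int\vartheta_1\lesssim TL^{2-d}\log^2L$, which is small.

(b) Majorize the indicator of the interval by a nonnegative function whose Fourier transform is bounded and supported in $[-1,1]$. Then use the bound just proved and $\int_{-1}^1\vartheta\lesssim1$.

(c) If the prescribed legs have equal charge, then $\omega=\pm2THp\cdot(v-p)$ with $v$ fixed. Put $W(u)=\sum_p\psi(p)e^{2iuHp\cdot(v-p)}$. Squaring and using (2.2) gives $|W|^2\lesssim L^dZ$. With the majorant from (b), $\sigma$ times the count is $O(\int_{-1}^1\vartheta^{1/2})$, which is small.

If the charges are opposite, we may assume that $p\ne0$ is fixed and count $q$. Let $\ell$ be a power of two comparable to $N^4L$, so that $|p|\le\ell$. The majorant and the continuous analogue of (2.2) bound the count by
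$$C\ell^dT^{-1}\big|\{|u|\le T:\ \|2uHp\|\le1/\ell\}\big|.$$
Suppose the first coordinate of $Hp$ has the largest modulus; the other cases are identical. Put $\alpha_j=(Hp)_j/(Hp)_1$. The last display is $O\big(\ell^{d-1}(1+R_p)/(T|p|)\big)$, where
$$R_p=\#\{1\le n\le X:\ \operatorname{dist}(n\alpha_j,\mathbb Z)\le1/\ell\ \text{ for }2\le j\le d\},\qquad X=CT|p|.$$
Fix $0<c_1\le1/10$ with $\kappa(1+2c_1)<d-2$. It suffices to show $R_p\le Y:=|p|T^{1/2-c_1}$.

Call $z=\max(n,n')/\gcd(n,n')$ the height of a pair $(n,n')$. The set of $\alpha\in[-1,1]$ for which $n\alpha$ and $n'\alpha$ are both within $1/\ell$ of $\mathbb Z$ has measure $O(\ell^{-2}+(\ell z)^{-1})$. To see this, reduce to coprime $n\le n'=z$. Then $\alpha$ is within $1/(z\ell)$ of one of $O(1+z/\ell)$ fractions $m/z$.

There are at most $2X$ pairs of each height, and $(\alpha_2,\dots,\alpha_d)$ has bounded density. If $R_p>Y$, at least $Y^2/2$ pairs of counted integers have height above $\sqrt{Y/2}$. Therefore
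$$\mathbb P(R_p>Y)\lesssim Y^{-2}\big(X^2\ell^{2-2d}+X\ell^{1-d}Y^{-1/2}\big)\lesssim T^{1+2c_1}\ell^{2-2d}+|p|^{-3/2}\ell^{1-d}.$$
The sum over $0<|p|\le\ell$ is small. Apply Borel–Cantelli in $\ell$, using the largest $T$ associated with each $\ell$.

(d) Test against $F\in C_c^\infty$. Write $|\phi_1(\omega)|^2=\int(t-s-|\tau|)_+e^{i\tau\omega}d\tau$ and substitute $v=TL^2\tau$. For fixed $v$, the sum over $p,q$ is a Riemann sum. By Fourier expansion of $F$, part (a) supplies an integrable majorant up to a small error. The limit is $h\int dv\int Fe^{2ivHp\cdot q}dp\,dq$. ∎

By (b) and (d), the measure $\delta(2Hp\cdot q)$ has uniformly bounded mass on products of unit cubes. So $\mathcal C$ is a bounded cubic map on the space of continuous functions with norm $\sum_{\nu\in\mathbb Z^d}\sup_{\nu+[0,1]^d}|n|$. The kinetic equation has a unique local solution in this space, and this is the solution meant in Theorem 1.

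## 3. Two Gaussian inequalities

Let $\mathsf A$ be a tensor, and split its legs into two sets $I$ and $J$. The *flattening* $\|\mathsf A\|_{I|J}$ is the operator norm of the resulting matrix. We use two standard facts.

* Flattenings do not decrease if the entries are replaced by upper bounds for their moduli.
* A contraction of several tensors can be applied one tensor at a time, in any order. Its norm is at most the product of the flattenings used.

Bounds for Gaussian matrices in terms of flattenings are developed in [DNY, BBvH, BLNvH]. See [MCF] for a Fock space approach to linear Gaussian series. The point of (b) below is that the flattenings isolating one Gaussian leg need not be small.

From now on, $\gamma,\gamma'$ denote independent standard real Gaussian vectors.

**Lemma 4.** Let all index sets have size at most $L^C$. Regard $x,y$ as matrix indices, and let $\alpha$ be the larger of the two flattenings that isolate $x$ or $y$.

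**(a)** For a tensor $\mathsf B(x,y,i)$,
$$\Big\|\sum_i\gamma_i\mathsf B_i\Big\|_{L^P}\lesssim\alpha+\sqrt P\min\big(\alpha,\|\mathsf B\|_{i|xy}\big).$$

**(b)** For a tensor $\mathsf A(x,y,i,j)$, let $\beta$ be its largest flattening and $\varepsilon$ its largest $2|2$ flattening. Then
$$\Big\|\sum_{i,j}\gamma_i\gamma_j'\mathsf A_{ij}\Big\|_{L^P}\lesssim\alpha+P\sqrt{\beta\varepsilon}.$$

*Proof.* Call the matrix $M$. We have $\mathbb E\|M\|^P\le\mathbb E\operatorname{Tr}(M^*M)^{P/2}$, and $L^{C/P}\lesssim1$. So it suffices to bound multiplication by $M$ and $M^*$, in Gaussian $L^2$, on vector-valued polynomials of degree at most $P$ in each Gaussian vector. The hypotheses are invariant under taking adjoints.

Identify the $n$-th Wiener chaos with symmetric $n$-tensors. Multiplication by $\gamma_i$ is then the sum of a creation operator and its adjoint. Creation appends a slot and applies $\sqrt{n+1}\operatorname{Sym}$. On tensors symmetric in the old slots,
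$$(n+1)\operatorname{Sym}=1+\sum_{l=1}^ns_l,$$
where $s_l$ swaps the new slot with slot $l$.

Let $M^+$ be the part of $M$ in which all Gaussian factors create. Let $V$ be the coefficient tensor viewed as a map from $x$ to the other legs, so that $\|V\|\le\alpha$. Put $R_l=V^*s_lV$. This operator is self-adjoint, and $\|R_l\|\le\alpha^2$.

(a) Here $(M^+)^*M^+=V^*V+\sum_lR_l$. The kernel of $R_l:(x,i')\to(x',i)$ is $\sum_y\bar{\mathsf B}(x',y,i')\mathsf B(x,y,i)$. Apply the first factor as $i'\to(x',y)$, then the second as $(x,y)\to i$. This gives $\|R_l\|\le\|\mathsf B\|_{i|xy}^2$, and hence the bound for $M^+$. The annihilation part is the adjoint of an operator of the same kind.

(b) The two parts with one creation and one annihilation have norm $O(P\varepsilon)$, by the flattenings $xj|yi$ and $xi|yj$. By adjunction it remains to bound $M^+$. With $s_l'$ the swaps for $\gamma'$,
$$(M^+)^*M^+=V^*\Big(1+\sum_ls_l\Big)\Big(1+\sum_{l'}s'_{l'}\Big)V.$$
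The argument in (a), applied to the pair $(i,j)$, gives $\|V^*s_ls'_{l'}V\|\le\varepsilon^2$.

For two distinct slots, the kernel of $R_2R_1:(x,i_1',i_2')\to(x'',i_1,i_2)$ is
$$\sum\bar{\mathsf A}(x'',y',i_2',j')\,\mathsf A(x',y',i_2,j')\,\bar{\mathsf A}(x',y,i_1',j)\,\mathsf A(x,y,i_1,j).$$
Apply these four factors from left to right, as the maps
$$i_2'\to(x'',y',j'),\qquad(y',j')\to(x',i_2),\qquad(x',i_1')\to(y,j),\qquad(x,y,j)\to i_1.$$
This gives $\|R_2R_1\|\le\beta^2\varepsilon^2$. By the Cotlar–Stein lemma, $\|\sum_lR_l\|\le\alpha^2+P\beta\varepsilon$. The primed swaps obey the same bound. Thus $\|M^+\|^2\le3\alpha^2+2P\beta\varepsilon+P^2\varepsilon^2$. ∎

The next lemma iterates Pisier's inequality, following Adamczak and Wolff [AW]. We write $DX$ for the real derivative in $g$, always measured in operator norm.

**Lemma 5.** Let $F(x_1,\dots,x_n)$ take values in a normed space and be real-affine in each Euclidean variable $x_i$. Let $X_i$ be polynomial maps of $g$, and let $1/r=\sum1/r_i\le1$. For $S\subset\{1,\dots,n\}$ put
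$$F_S=\big(\mathbb E\,\partial_SF(X)\big)(\gamma^{(i)},\,i\in S),$$
where the $\gamma^{(i)}$ are independent standard Gaussian vectors. Then
$$\|F(X)\|_{L^r}\lesssim_n\sum_S\|F_S\|_{L^{\max r_i}}\prod_{i\in S}\|DX_i\|_{L^{r_i}}.$$

*Proof.* Pisier's inequality [Pi, Theorem 2.2] states that
$$\|G-\mathbb EG\|_{L^r}\le\tfrac\pi2\|DG(g)g'\|_{L^r}$$
for $G$ with values in any normed space, where $g'$ is an independent copy of $g$.

Given $g$, the vector $\|DX_i\|\gamma^{(i)}$ has the law of $DX_i\,g'$ plus an independent centred Gaussian. By Jensen's and Hölder's inequalities,
$$\|F(X)-\mathbb EF(X)\|_{L^r}\lesssim\sum_i\|DX_i\|_{L^{r_i}}\,\|\partial_iF(X)\gamma^{(i)}\|_{L_g^{\tilde r_i}L^r_{\gamma^{(i)}}},\qquad\frac1{\tilde r_i}=\frac1r-\frac1{r_i}.$$
Now induct on $n$, viewing $\partial_iF(\cdot)\gamma^{(i)}$ as a map with values in $L^r_{\gamma^{(i)}}$. ∎

Our maps are complex-linear or antilinear in each argument. Splitting $\gamma^{(i)}$ into real and imaginary parts reduces to the real vectors of Lemma 4.

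## 4. Multilinear estimates

A *field* of odd degree $m\le N$ is a finitely supported sequence $X=(X_k)$ in which each $X_k$ is a linear combination of monomials
$$g_{j_1}\bar g_{j_2}\cdots g_{j_m},\qquad j_1-j_2+\dots+j_m=k.$$
A product of components of fields and their conjugates has mean zero unless its charges and its signed frequencies both sum to zero.

Define the Galilean shifts and differences
$$(S_jX)_k(g)=X_{k+e_j}(g_{\cdot-e_j}),\qquad\nabla_j=L(S_j-1).$$
They map fields to fields. On deterministic sequences they are the ordinary shifts and differences. Since $\eta$ and $\omega$ do not depend on $k$,
$$S_j\,\mathcal N[f](X,Y,Z)=\mathcal N[f](S_jX,S_jY,S_jZ).$$
So the discrete Leibniz rule applies to $\mathcal N[f]$. It also applies to expectations of products. Define the shift-invariant norms
$$|X|_M=\sum_{|\alpha|\le M}\|D\nabla^\alpha X\|_{L^{P/m}},\qquad[X]_M=L^{-d/2}\sum_{|\alpha|\le M}\|\nabla^\alpha X\|_{L^{P/m}(\ell^2)}.$$
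The exponent $P/m$ makes Hölder's inequality compatible with adding degrees.

By Lemma 5, for $\|\varphi\|_{\ell^2}\le1$ and $2\le r\le P/m$,
$$\|\langle X,\varphi\rangle\|_{L^r}\lesssim\sqrt r\,|X|_0.\tag{4.1}$$
In particular, $[X]_M\lesssim|X|_M$ if $X$ is supported in a block. For a finitely supported sequence $\rho$, Cauchy–Schwarz and Parseval give
$$\|\rho\|_{\ell^\infty}\lesssim\|\hat\rho\|_{L^1(\mathbb T^d)}\lesssim L^{-d/2}\sum_{|\alpha|\le d}\|\nabla^\alpha\rho\|_{\ell^2}.\tag{4.2}$$

Put $\mathcal N_{st}=\int_s^t\mathcal N_\tau\,d\tau$. We consider two kinds of multilinear maps $\mathcal M$, each with a size $\Gamma$.

* **Cubic:** $\mathcal M=\mathcal N[f]$, with $\Gamma=\Gamma(f)=\|f\|_2+L^{-c}\|f\|_1$ for a sufficiently small fixed $c>0$.
* **Quintic:** insert $\mathcal N_{s\tau}$ into one slot of $\mathcal N_\tau$ and integrate over $\tau\in[s,t]\subset[0,1]$. Here $\Gamma=h=t-s$, and we assume $h\ge h_0$.

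**Proposition 6.** Fill all but one slot of $\mathcal M$, in any order, with fields $X_1,X_2,\dots$ supported in blocks, of total degree $m\le N$. Restrict the free slot to a block. The resulting random operator $M$ on $\ell^2$ satisfies
$$\|M\|_{L^{P/m}}\lesssim\Gamma\,\big(|X_1|_0+[X_1]_d\big)\prod_{i\ge2}|X_i|_d .$$

*Proof.* Normalize the norms of the fields to $1$. By momentum conservation, all frequencies lie in blocks. By Lemma 5 it suffices to bound in $L^P$ the matrices in which some fields are replaced by independent Gaussians and the others are averaged. The number of averaged fields must be even.

**Step 1: cubic maps.** Let $\mathsf A_f=\sigma\eta f(\omega)$ be the tensor of the vertex. Any leg is determined by the other three. So by Lemma 3(b), its $1|3$ flattenings are $O(\|f\|_2)$. By Lemma 3(c) and Schur's test, its $2|2$ flattenings are $O(L^{-c}\|f\|_1)$.

Lemma 4(b) and the inequality $P\sqrt{\beta\varepsilon}\le\beta+P^2\varepsilon$ bound the term with two Gaussians. By (D), the averaged term is diagonal with entries $O(\sigma|f(0)|)$.

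**Step 2: quintic maps, four Gaussians.** The tensor is
$$\mathsf T=\pm\sigma^2\eta_1\eta_2\,\phi_2(\omega_1,\omega_2).$$
It has two vertices joined by an edge. Call the legs of the inner vertex $1,2,3$ and those of the outer vertex $4,5,6$.

By Lemma 3(b) and (2.1), the $1|5$ flattenings are $O(\|\phi_2\|_2)=O(h)$. The flattening $123|456$ is also $O(h)$. Indeed, it is block diagonal in the frequency of the joining edge, and each diagonal part has Hilbert–Schmidt norm $O(h)$.

All other flattenings are small. To prove this, we may restrict $\omega_1,\omega_2$ to unit intervals and take absolute values, at the cost of a factor $\|\phi_2\|_1$. Up to symmetry, the numbers of input legs at the two vertices are $(2,0)$, $(1,1)$ or $(2,1)$. Apply the first vertex and then the second. Counting the joining edge, the numbers of inputs become $(2,1)$, $(1,2)$ or $(2,2)$. By Step 1, both factors are bounded and at least one is small.

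At least two inner legs are Gaussian, say $2$ and $3$. Contract them with their Gaussians, to get a random tensor $\mathsf U$ with legs $1,4,5,6$. Apply Lemma 4(b) to each flattening $I|J$ of $\mathsf U$, with $x=I$ and $y=J$. The parameter $\varepsilon$ involves only the flattenings
$$I2|J3,\qquad I3|J2,\qquad IJ|23$$
of $\mathsf T$, and these are small. Hence, in $L^P$, the $1|3$ flattenings of $\mathsf U$ are $O(h)$ and its $2|2$ flattenings are small. Apply Lemma 4(b) again, conditionally on $\mathsf U$. This gives the bound $O(h)$.

**Step 3: two Gaussians.** The two averaged legs have opposite charges and a common frequency $l$. They contribute a covariance $\rho(l)$. By the Leibniz rule, (4.1) and (4.2), $\|\hat\rho\|_{L^1}\lesssim1$.

The four remaining legs satisfy the momentum relation of a single vertex. This vertex has its own $p,q,\eta$, and $\omega=\omega_1+\omega_2$. Let $\mathsf T'$ be the resulting tensor. Then
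$$|\mathsf T'|\lesssim L^{-c}\sigma f(\omega)\quad\text{for some }f\ge0\text{ with }\|f\|_1\lesssim\|\phi_2\|_1.\tag{4.3}$$
This follows from Lemma 3(c) if the averaged legs lie at different vertices, and from (D) otherwise. Decompose
$$\mathsf T'=\eta\mathsf T'+1_{p=0}\mathsf T'+1_{q=0}\mathsf T'.$$
By (4.3) and Step 1, all flattenings of $\eta\mathsf T'$ are small. By Lemma 4(b), so is its contribution.

Each of the other two terms has the form $1_{x=x'}1_{y=y'}K(x,y)$. In such a term the six legs of $\mathsf T$ form three pairs, each with equal frequencies and opposite charges. We claim:
$$\|K\|\lesssim h,\quad\text{and the rows and columns of }K\text{ have small }\ell^2\text{ norms}.\tag{4.4}$$

If one pair lies at a single vertex, another lies at the other vertex. By (D), $K$ is then diagonal with entries $O(\sigma^2)$. Otherwise the two vertices carry the same four frequencies, and
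$$K(x,y)=\pm\sigma^2\sum_l\eta_1^2\,\rho(l)\,\phi_2(\omega_1,-\omega_1),\qquad\phi_2(\omega,-\omega)=\int_0^h(h-\tau)e^{-i\tau\omega}d\tau .$$
The entries are small by (4.3). The rows and columns have $\ell^1$ norm $O(\|\phi_2\|_1)$ by Lemma 3(b). This proves the second part of (4.4).

For the first part, let $p,q$ now be the variables of the inner vertex. Both $y-x$ and $l-x$ are linear in $p,q$. Insert bumps in $p$ and $q$ equal to $1$ on all relevant values, and expand $\rho$ in Fourier modes. Up to restriction to blocks, $K$ is then an average against $\hat\rho$ of modulations composed with convolutions. By Lemma 3(a), the symbols of these convolutions are $O(h\int_0^1\vartheta)=O(h)$. This proves (4.4).

The random matrix given by $1_{x=x'}1_{y=y'}K(x,y)$ has one of two forms, up to transposition.

* It is diagonal, with entries $\sum_yK(x,y)\gamma_y\gamma_y'$. Its norm is small by (4.4).
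* It is $\operatorname{diag}(\gamma)K\operatorname{diag}(\gamma')$. By Lemma 4(a) and (4.4), $K\operatorname{diag}(\gamma')$ has norm $O(h)$ in $L^P$. Its rows are still small. A second application of Lemma 4(a) gives $O(h)$.

**Step 4: no Gaussians.** The matrix $\mathbb EM$ is diagonal. Write the fourth moment of the fields as the sum of three pairings and the cumulant $\mathfrak c(l_1,\dots,l_4)$.

A pairing gives entries $\sum_yK(x,y)\rho'(y)$, where $K$ is as in Step 3 and $\rho'$ is another covariance. Expand both covariances in Fourier modes. Lemma 3(a) then gives $O(h)$.

For the cumulant, we suppress conjugation signs. For any coefficients $w(l_2,l_3,l_4)$,
$$\sum w\,\mathfrak c(l_1,\cdot)=\mathbb E[X_{1,l_1}W],$$
where
$$W=\sum w\,\big(X_2X_3X_4-X_2\mathbb E[X_3X_4]-X_3\mathbb E[X_2X_4]-X_4\mathbb E[X_2X_3]\big)$$
and $X_i$ stands for $X_{i,l_i}$. As a polynomial in $X_2,X_3,X_4$, the function $W$ has vanishing expected derivatives of orders $0$, $1$ and $2$. So Lemma 5 gives $\|W\|_{L^2}\lesssim\|w\|_{\ell^2}\prod_{i\ge2}|X_i|_0$. By duality,
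$$\|\mathfrak c\|_{\ell^2}\lesssim L^{d/2}[X_1]_0\prod_{i\ge2}|X_i|_0.$$

The corresponding diagonal entry is $e(k)=\sum\mathsf T(k,k,\cdot)\,\mathfrak c$, which makes sense for all $k$. The $2|4$ flattenings of $\mathsf T$ are small, so $L^{-d/2}\|e\|_{\ell^2(B)}$ is small on any block $B$. By the Leibniz rule, the same holds for $\nabla^\alpha e$ with $|\alpha|\le d$. Multiplying by a bump and applying (4.2), we find that $e$ is uniformly small. ∎

Take a smooth partition of unity $\chi_\nu(k)=\chi(k/L-\nu)$, $\nu\in\mathbb Z^d$, with $\chi\in C_c^\infty$. Set
$$\|X\|_*=\sum_\nu\big(|\chi_\nu X|_{2d}+[\chi_\nu X]_{3d}\big).$$
Let $A$ be supported in $|\xi|\le R_0$, with $R_0\ge1$. Let $\mathcal B$ be the finite-dimensional space of sequences $y=(y_m)$, indexed by odd $m\le N$, with these properties: $y_m$ is a field of degree $m$, it is supported in $|k|\le mR_0L$, and it depends only on $(g_j)_{|j|\le R_0L}$. Give it the norm
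$$\|y\|_{\mathcal B}=\sum_m2^m\|y_m\|_*.$$
Our multilinear maps act on $\mathcal B$ if we discard the terms of degree above $N$.

**Corollary 7.** Each map $\mathcal M$ has multilinear norm $O(\Gamma)$ on $\mathcal B$.

*Proof.* By multilinearity, we may take fields supported in single blocks. The output then meets the supports of $O(1)$ functions $\chi_\nu$. Apply the Leibniz rule.

For $|\cdot|_{2d}$, put the factor on which $D$ falls in the free slot. Let $X_1$ be the remaining factor with the most differences. It has at most $2d$ differences, and the others have at most $d$.

For $[\cdot]_{3d}$, put the factor with the most differences in the free slot, and let $X_1$ be the next. It has at most $3d/2$ differences, and the others have at most $d$.

In both cases Proposition 6 and Hölder's inequality give the bound. ∎

## 5. A geometric bound on the Dyson series

Let $y(\tau)\in\mathcal B$ solve $\dot y=\mathcal N_\tau(y,y,y)$, with $y_1(0)=a(0)$ and all other components initially zero. The system is triangular. Its solution $y_m$ is the term of degree $m$ in the Dyson series.

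Write $F_{st}(z)=\mathcal N_{st}(z,z,z)$. Let $W_{st}(z)$ be the sum of the three quintic maps, with all arguments equal to $z$. Put
$$R_{st}=y(t)-y(s)-F_{st}(y(s))-W_{st}(y(s)).$$
A *grid point* is a multiple of $h_0$.

**Proposition 8.** There is $\delta>0$ such that, for large $L$, $\|y(\tau)\|_{\mathcal B}\lesssim1$ on $[0,2\delta]$. For grid points $s<t\le2\delta$, moreover, $\|R_{st}\|_{\mathcal B}\le(t-s)^{5/4}$.

*Proof.* **One grid step.** For a Banach space $E$, let $\mathcal A(E)$ be the space of $2\pi$-periodic functions $\sum z_je^{ijx}$ with norm $\sum\|z_j\|_E$. Fix $\chi_0\in C_c^\infty(-\pi,\pi)$ equal to $1$ on $[0,1]$. Define $\mathcal JG(x)=\chi_0(x)\int_0^xG$. Then $\|\mathcal Je^{ijx}\|_{\mathcal A}\lesssim\langle j\rangle^{-1}$. Also
$$h_0\chi_0(x)\,\mathcal N_{s+h_0x}=\sum_je^{ijx}\mathcal N[f_j],\qquad f_j(\omega)=\frac{h_0e^{is\omega}}{2\pi}\int\chi_0(x)e^{i(h_0\omega-j)x}dx .$$
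These symbols satisfy
$$\Gamma(f_j)\lesssim\sqrt{h_0}\quad\text{for all }j,\qquad\Gamma(f_j)\lesssim j^{-2}\quad\text{for }|j|\ge L^C.\tag{5.1}$$

By Corollary 7, the trilinear map $\mathcal J(h_0\chi_0\mathcal N_{s+h_0x})$ has norm $\mu\lesssim\sqrt{h_0}\log L$ on $\mathcal A(\mathcal B)$. Suppose $y(s)$ is bounded. The contraction principle shows that $x\mapsto y(s+h_0x)$, for $x\in[0,1]$, has an extension within $O(\mu)$ of the constant $y(s)$ in $\mathcal A(\mathcal B)$. Iterating the equation gives
$$\|R_{s,s+h_0}\|\lesssim\mu^3=o(h_0^{5/4}).\tag{5.2}$$

**Many steps.** We follow Davie [Da]. By Corollary 7 and (2.1), for $h=t-s\ge h_0$ the polynomials $F_{st}$ and $W_{st}$ have norms $O(\sqrt h)$ and $O(h)$.

We prove the bound on $R_{st}$ together with $\|y(t)\|\le\|y(0)\|+1$. The induction is on the grid point $t$, and for fixed $t$ on $t-s$. Note that $\|y(0)\|\lesssim1$. The case $h=h_0$ is (5.2).

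Otherwise, choose a grid point $u$ that divides $[s,t]$ into parts of length at most $2h/3$. From $W_{st}=W_{su}+W_{ut}+F_{ut}'F_{su}$ we get
$$\begin{aligned}R_{st}=R_{su}+R_{ut}&+\big[F_{ut}(y(u))-F_{ut}(y(s))-F_{ut}'(y(s))F_{su}(y(s))\big]\\&+\big[W_{ut}(y(u))-W_{ut}(y(s))\big].\end{aligned}$$
By induction, $y(u)-y(s)=F_{su}(y(s))+O(h)=O(\sqrt h)$. So both brackets are $O(h^{3/2})$, and
$$\|R_{st}\|\le(2/3)^{1/4}h^{5/4}+Ch^{3/2}\le h^{5/4}$$
if $\delta$ is small enough. Taking $s=0$ gives $\|y(t)-y(0)\|\le C\sqrt\delta\le1$. This closes the induction. The one-step estimate covers the times between grid points. ∎

The proof also gives
$$\|y(t)-y(s)\|_{\mathcal B}\lesssim|t-s|^{1/2}+\mu\qquad(0\le s,t\le2\delta).\tag{5.3}$$

## 6. The true solution

Let $b=\sum_my_m$. It is supported in $|k|\le\Lambda:=R_0NL$. Put
$$v_m=L^{-d/2}\sum_k(y_m)_ke^{ik\cdot x-itQ(k)},\qquad v=\sum_mv_m.$$
The linearization of the equation at $b$ is
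$$\mathcal Lw=2\mathcal N_\tau(w,b,b)+\mathcal N_\tau(b,w,b).$$
The error made by $b$ has size about $2^{-N}$, so a lossy bound on the linearized flow is enough.

**The event $\mathcal E_L$.** Let $r=\log^3L$. By (4.1) and Proposition 8, $\|v_m(t,x)\|_{L^r}\lesssim\sqrt r\,2^{-m}$ at each point. First derivatives obey the same bound with a factor $L^C$. Apply Morrey's inequality on cubes of side $L^{-C}$, noting that $L^{C/r}\lesssim1$. By Markov's inequality,
$$\sup_{t\le2\delta T,\ x}|v_m|\le2^{-m}\log^2L\qquad\text{for all }m,\tag{6.1}$$
except with probability at most $Ne^{-r}$.

Let $\Pi$ project onto $|k|\le N^3L$, and fix a grid interval $[s,s+h_0]$. Using the extension of $y$ from §5, define
$$\mathcal V_\Pi=\mathcal J(h_0\chi_0\Pi\mathcal L\Pi)\quad\text{on }\mathcal A(\ell^2).$$
Let $Z_n$ be the norm of the $n$-th Fourier coefficient of $h_0\chi_0\Pi\mathcal L\Pi$. We treat the linear and antilinear parts separately and add their norms.

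The cubic case of Proposition 6 holds in $L^r$ on the whole range of $\Pi$. Indeed, for block-supported fields, disjoint cubes of side $L$ are mapped into blocks of bounded overlap. So we need only a maximum over $O(N^{3d})$ cubes, and $N^{3d/r}\lesssim1$.

By (5.1) and Young's inequality, $\|Z\|_{L^r(\ell^r)}\lesssim\sqrt{h_0}$. Moreover,
$$\|\mathcal V_\Pi\|\lesssim\sup_j\sum_n\frac{Z_n}{\langle n+j\rangle}\lesssim r\|Z\|_{\ell^r}.$$
Hence $\|\mathcal V_\Pi\|\le1/2$ except with probability at most $e^{-r}$.

Let $\mathcal E_L$ be the event that (6.1) holds and that $\|\mathcal V_\Pi\|\le1/2$ on every grid interval meeting $[0,\delta]$. It has the required probability. On $\mathcal E_L$ we have $\|\mathcal L\|\le L^C$, and
$$\|\dot b-\mathcal N_\tau(b,b,b)\|_{H^d}\le L^C2^{-N},\tag{6.2}$$
because this error consists of terms of degree above $N$.

**High frequencies.** Let $\Pi_{\rm hi}$ project onto $|k|>C_1\Lambda$, with $C_1$ a large constant, and put $\Pi_{\rm lo}=1-\Pi_{\rm hi}$. We claim that the propagator of $\Pi_{\rm hi}\mathcal L\Pi_{\rm hi}$ is bounded on $\ell^2$. In the original variables its equation is
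$$(i\partial_t+\Delta_H)z=\lambda^2\Pi_{\rm hi}(2Vz+v^2\bar z),$$
where $V$ is $|v|^2$ minus its mean. Thus
$$\partial_t\|z\|_2^2=2\lambda^2\operatorname{Im}\int v^2\bar z^2.$$

We remove this term by a normal form. If $k,k'$ are frequencies of $z$ and $k_1,k_3$ are frequencies of $v$, then
$$\Omega=Q(k)+Q(k')-Q(k_1)-Q(k_3)\ge\Lambda^2.$$
Choose $\rho_0$ such that $\int\rho_0(s)e^{isx}ds$ is smooth and equals $1/x$ for $|x|\ge1$. By Plancherel, $|\rho_0|$ has finite moments of all orders. Define
$$\Phi(t)=\int\rho_0(\Lambda^2s)\int_{\mathbb T^d}(e^{is\Delta_H}v)^2\,\overline{(e^{is\Delta_H}z)}^{\,2}\,dx\,ds .$$
This is the form $\int v^2\bar z^2$ with the multiplier $1/\Omega$ inserted.

On functions with frequencies $O(\Lambda)$, the operator $e^{is\Delta_H}$ has $L^\infty$ norm $O(\langle\Lambda^2s\rangle^C)$. So (6.1), (6.2) and the equation for $z$ give
$$|\Phi|\lesssim\Lambda^{-2}\log^4L\,\|z\|_2^2,\qquad\Big|\partial_t\Phi-i\int v^2\bar z^2\Big|\lesssim\lambda^2\Lambda^{-2}\log^8L\,\|z\|_2^2 .$$
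Since $\lambda^2\le L$, the energy $\|z\|_2^2+2\lambda^2\operatorname{Re}\Phi$ is comparable to $\|z\|_2^2$. Its logarithmic derivative is $O(\lambda^4\Lambda^{-2}\log^8L)$. As $\lambda^4T\le L^2$, the claim follows.

**The linearized flow.** Suppose $\dot w=\mathcal Lw+G$ on $[s,s+h_0]$. Write $w=w_0+\mathcal Vw$, where
$$w_0=w(s)+\int_s^\tau G,\qquad\mathcal Vz=\int_s^\tau\mathcal Lz .$$
For continuous $z$, the function $\mathcal Vz$ is Lipschitz. It therefore has an extension in $\mathcal A(\ell^2)$ of norm at most $L^C\sup\|z\|$.

The operator $\mathcal L$ changes $|k|$ by at most $2\Lambda$. So for $1\le j\le N$ we have $\Pi_{\rm lo}\mathcal V^j=\Pi_{\rm lo}\mathcal V_\Pi^{j-1}\Pi\mathcal V$ on the interval. Iterating the equation $N$ times gives
$$\sup\|\Pi_{\rm lo}w\|\le L^C\sup\|w_0\|+L^C2^{-N}\sup\|w\|.$$
The high-frequency bound gives
$$\sup\|\Pi_{\rm hi}w\|\lesssim\|w(s)\|+\int\|G\|+L^C\sup\|\Pi_{\rm lo}w\|.$$
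Together these imply $\sup\|w\|\le L^C(\|w(s)\|+\int\|G\|)$.

Iterate over the $O(1/h_0)$ grid intervals. If $w(0)=0$, we obtain the case $j=0$ of
$$\|w(\tau)\|_{H^j}\le e^{C\log^{21}L}\int_0^\tau\|G\|_{H^j},\qquad0\le j\le d.\tag{6.3}$$
The other cases follow by induction on $j$. Indeed, commuting $j$ spatial derivatives with $\mathcal L$ produces a source of size $L^C\|w\|_{H^{j-1}}$.

**The nonlinear equation.** Put $w=a-b$. Since $H^d$ is an algebra, (6.2) shows that $\dot w=\mathcal Lw+G$ with
$$\|G\|_{H^d}\le L^C\big(2^{-N}+\|w\|_{H^d}^2+\|w\|_{H^d}^3\big).$$
Recall that $N\ge\log^{30}L$. Local well-posedness in $H^d$, (6.3) and a continuity argument give a solution on $[0,\delta]$, with
$$\sup_{\tau\le\delta}\|a-b\|_{H^d}\le2^{-N/2}\qquad\text{on }\mathcal E_L.$$
It is smooth by persistence of regularity. This proves part 1 of Theorem 1.

By (4.1) and Hölder's inequality, it follows that
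$$\Big\|\sum_k\big|1_{\mathcal E_L}I_k-|b_k|^2\big|\Big\|_{L^2}\longrightarrow0\tag{6.4}$$
uniformly in time. The Gaussian Poincaré inequality gives
$$\operatorname{Var}\sum_k\varphi_k|b_k|^2\lesssim\mathbb E\Big[\|Db\|^2\sum_k\varphi_k^2|b_k|^2\Big]\lesssim\sum_k\varphi_k^2 .$$
With (6.4), this proves part 3.

## 7. Identification of the limit

Let $n_L(\tau,k)=\mathbb E|b_k(\tau)|^2$. By Proposition 8, the supports of the $y_m$, and (5.3),
$$n_L\lesssim2^{-|k|/(R_0L)},\qquad|\nabla n_L|\lesssim1,\qquad|n_L(t,k)-n_L(s,k)|\lesssim|t-s|^{1/2}+o(1).$$
So every sequence $L\to\infty$ has a subsequence along which $n_L(\tau,k)-n(\tau,k/L)\to0$ uniformly. The limit $n$ is continuous and decays exponentially. We will prove
$$n(t)-n(s)=(t-s)\,\mathcal C(n(s))+O\big((t-s)^{5/4}\big)\qquad(s<t).\tag{7.1}$$
Summing over fine partitions then shows that $n$ solves the kinetic equation. Uniqueness, the exponential decay and (6.4) give part 2 of Theorem 1.

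Fix $s<t$, replace them by nearest grid points, and put $h=t-s$. Write $F$ and $W$ for the sums of the components of $F_{st}(y(s))$ and $W_{st}(y(s))$. By Proposition 8,
$$n_L(t,k)-n_L(s,k)=2\operatorname{Re}\mathbb E\,\overline{b_k(s)}F_k+\mathbb E|F_k|^2+2\operatorname{Re}\mathbb E\,\overline{b_k(s)}W_k+O(h^{5/4}).\tag{7.2}$$
These expectations involve fourth and sixth moments of $b(s)$. Their *pair part* is what results from evaluating these moments by Wick's rule, as if $b(s)$ were Gaussian.

### The pair part

By (D), pairings within one vertex contribute $O(\sigma)$. The other pairings give
$$\mathbb E|F_k|^2:\quad2\sigma^2\sum\eta^2|\phi_1(\omega)|^2\,n_1n_2n_3,$$
$$\mathbb E\,\overline{b_k}W_k:\quad2\sigma^2\sum\eta^2\phi_2(-\omega,\omega)\,\big(nn_1n_3-nn_2n_3-nn_1n_2\big).$$
Here the factors are the values of $n_L(s)$ at the four legs. We have $2\operatorname{Re}\phi_2(-\omega,\omega)=|\phi_1(\omega)|^2$. So by Lemma 3(d), the pair part of (7.2) tends to $h\,\mathcal C(n(s))(\xi)$ when $k/L\to\xi$. Lemma 3(b) and the exponential decay control the tails.

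It remains to show that the rest tends to zero. Expand each factor $b(s)$ by degree. The term with degrees $(m_i)$ is $O(2^{-\sum m_i})$ uniformly in $L$, by Corollary 7. Its pair part obeys the same bound, by Lemma 3(a) and Fourier expansion of the covariances, as in Step 4 of Proposition 6. **By dominated convergence, we may therefore fix the degrees.** Constants may now depend on them.

### Diagrams of fixed order

Expand each $y_m(s)$ into ternary trees by Duhamel's formula, and apply Wick's formula to the $g_j$. We get a finite sum over connected 4-regular multigraphs $G$, the molecules of [DH2]. They have the following structure.

* Each edge carries a frequency of size $O(L)$, and has opposite charges at its two ends.
* One *root* edge has frequency $k$.
* Each edge $e$ formed by pairing two leaves has weight $n_0(k_e/L)$.
* One or two *new* vertices have times in $[s,t]$. The other vertices are *old* and have times in $[0,s]$.

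The time domain is a finite union of products of simplices.

Let $\mathfrak n(G)$ be $\sigma^{|G|}$ times the largest number of frequency configurations with a prescribed root frequency, all $\eta_v\ne0$, and each $\omega_v$ in a prescribed unit interval. Here $|G|$ is the number of vertices. By (2.1), the value of $G$ is $O(\mathfrak n(G)\log^CL)$.

Every edge cut of $G$ has even size. The two edges of a 2-edge cut have equal frequencies. Cutting them and joining the loose ends on each side gives two smaller graphs. Call $G$ *melonic* if it consists of two vertices joined by four edges, or if it splits in this way into two melonic graphs.

**Lemma 9.** We always have $\mathfrak n(G)\lesssim1$. If $G$ is not melonic, $\mathfrak n(G)$ is small.

*Proof.* If $G$ splits into $G_1$ and $G_2$, then $\mathfrak n(G)\le\mathfrak n(G_1)\mathfrak n(G_2)$. A piece that does not contain the root is rooted at its new edge. By induction we may assume that $G$ has no 2-edge cut.

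If $|G|=1$, then $\mathfrak n(G)\le\sigma$ by (D). If $|G|=2$, then $G$ is melonic and Lemma 3(b) applies.

Let $|G|\ge3$. Then $G$ has no loops, cut vertices or triple edges. By the $st$-numbering theorem for 2-connected graphs [LEC], the vertices can be ordered as follows: the ends of the root come first and last, and every other vertex has both an earlier and a later neighbour.

Say that a vertex has *type* $j$ if $j$ of its edges lead backwards. We count the root as backward at its first end and forward at its other end. All types lie in $\{1,2,3\}$ and their mean is $2$. So types $1$ and $3$ occur equally often.

Choose the frequencies in this order. By Lemma 3, vertices of types $1,2,3$ contribute to $\mathfrak n(G)$ the factors
$$O(\sigma^{-1}),\qquad O(L^{-c}),\qquad\sigma .$$
So we are done if type $2$ occurs.

Otherwise, let $w$ be the first vertex of type $3$, and let $u$ be its last earlier neighbour. Move $w$ to just after $u$; this changes no type. The vertex $u$ has type $1$. It is not the first vertex, since there are no triple edges.

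If $uw$ is a single edge, swap $u$ and $w$. Both then have type $2$, and we are done.

If $uw$ is a double edge, then $u$ and $w$ each have one edge to the vertices before $u$. Call these $e$ and $e'$. The four legs leaving $\{u,w\}$ satisfy the constraints of a single vertex, with $\omega=\omega_u+\omega_w$. We split the configurations into two classes.

* **The legs $e,e'$ have equal frequencies and opposite charges.** Their other ends lie at vertices of type $1$. At the later of these, a second frequency is prescribed; if the two vertices coincide, (D) applies. In either case that vertex contributes a small factor in place of $\sigma^{-1}$.
* **All other configurations.** By Lemma 3(c), the two forward legs have $O(L^{-c}\sigma^{-1})$ choices. The double edge then has $O(L^{-c}\sigma^{-1})$ choices. So $u$ and $w$ together contribute a small factor in place of $\sigma^{-1}\sigma$. ∎

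By induction on the definition, the vertices of a melonic graph come in *partner* pairs $v,v'$ with three properties.

1. Partners carry the same four frequencies, and $\omega_{v'}=-\omega_v$.
2. The frequencies are parametrized linearly by $k$ and one free pair $(p,q)$ for each pair of partners.
3. Deleting two partners leaves four connected pieces, possibly bare edges. Each piece joins one leg of $v$ to one leg of $v'$.

Insert bumps in the variables $(p,q)$ and expand the weights $n_0$ in Fourier integrals. The frequency sum then factors. By Lemma 3(a), the value of $G$ is at most a constant times
$$\int\prod_{\{v,v'\}}\vartheta(\tau_v-\tau_{v'})\prod_vd\tau_v .$$
If a new vertex has an old partner, this is small, because
$$\int_s^t\!\int_0^s\vartheta(\tau-\tau')\,d\tau'd\tau\le\int_0^1\tau\,\vartheta(\tau)\,d\tau\lesssim L^{-c}.$$

So the only graphs that survive have two new vertices which are partners. By property 3, the six trees coming from the factors $b(s)$ are then connected to one another in three separate pairs. Such graphs belong to the pair part. This proves (7.1), and completes the proof of Theorem 1. ∎

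## 8. The square torus

Now let $H=\mathrm{Id}$, $\kappa>0$ and $T=\sqrt{T_{\rm kin}}$. Then $\sigma=L^{1-d}$ and $\omega\in2T\mathbb Z$.

**Lemma 10.** The cubic cases of Proposition 6 and Corollary 7 hold with $\Gamma(f)=\sum_j|f(2Tj)|$, where the sum is over $|2Tj|\le L^{\kappa+3}$.

*Proof.* By Lemma 5 and (D), it suffices to treat the tensor $\sigma\eta1_{p\cdot q=j}$ with two Gaussian legs. We must show that it gives a matrix of norm $O(1)$ in $L^P$, uniformly in $j$.

We first count solutions. By Dirichlet's theorem, write $u/\pi=m/n+\beta$, with $m,n$ coprime, $n\le2L$ and $|\beta|\le1/(2nL)$. If $p$ is counted by $Z(u)$, then $n$ divides each $p_i$, and $|p_i\beta|\le1/L$. Hence
$$Z(u)\lesssim1+(L/n)^d\langle L^2\beta\rangle^{-d},\qquad\int_0^\pi Z\lesssim L^{d-2}.$$
By (2.2), the equation $p\cdot q=j$ has $O(\sigma^{-2})$ solutions in a pair of blocks. This bounds the $1|3$ flattenings.

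Let $\mathcal P$ be the set of nonzero multiples of primitive vectors of length at most $L^{1/(4d)}$. A block contains $O(L^{5/4})$ points of $\mathcal P$. Decompose
$$\eta=(\eta-1_{p\in\mathcal P}-1_{q\in\mathcal P})+1_{p\in\mathcal P}+1_{q\in\mathcal P}.$$

The first piece has small $2|2$ flattenings. This follows from Schur's test and the counts below, which are symmetric in $p$ and $q$.

* If $p\pm q$ is fixed, then $p$ lies on a sphere. The divisor bound for sums of two squares gives $L^{d-2+o(1)}$ choices.
* If $p\in\mathcal P\cup\{0\}$ is fixed, the coefficient vanishes unless $q\in\mathcal P\cup\{0\}$. This leaves $O(L^{5/4})$ choices.
* For any other fixed $p$, the vector $q$ lies in a translate of a hyperplane lattice of covolume above $L^{1/(4d)}$. If the solutions in the block span the hyperplane affinely, a volume comparison gives $O(L^{d-1-1/(4d)})$ choices. Otherwise there are $O(L^{d-2})$.

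So Lemma 4(b) bounds the first piece.

The other two pieces are symmetric. The tensor $\sigma1_{p\in\mathcal P}1_{p\cdot q=j}$ factors as $\sum_z\mathsf B(k,k_1,z)\mathsf B'(k_3,k_2,z)$. Here $z=(p,m)\in\mathcal P\times\mathbb Z$, and
$$\mathsf B=\sqrt\sigma\,1_{k_1-k=p}\,1_{p\cdot k=m},\qquad\mathsf B'=\sqrt\sigma\,1_{k_2-k_3=p}\,1_{p\cdot k_3=m+j}.$$
For both factors, the flattening that isolates $z$ is $O(\sqrt{\sigma L^{d-1}})=O(1)$. The other two flattenings are $O(\sqrt{\sigma L^{5/4}})$, which is small.

If each factor has one Gaussian leg, Lemma 4(a) bounds each of the two independent matrices by $O(1)$. Suppose instead that one factor, say $\mathsf B$, has both. Lemma 4(a) bounds the matrix $\mathsf B(\gamma')$ by $O(1)$. Conditionally on $\gamma'$, our matrix is a Gaussian series in $\gamma$ with $\alpha\lesssim L^{-c}\|\mathsf B(\gamma')\|$. It is therefore small, again by Lemma 4(a). ∎

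*Proof of Theorem 2.* Since $Th_0\ge1$, estimate (5.1) now holds with $h_0$ in place of $\sqrt{h_0}$. So the one-step argument of §5 applies with $\mu\lesssim h_0\log L$.

Let $\mathcal N^0=\mathcal N[1_{\{0\}}]$. By Lemma 10, $\mathcal N^0$ is bounded on $\mathcal B$, and $\mathcal N_{s,s+h_0}=h_0\mathcal N^0+O(T^{-1}\log L)$. As long as $y(s)$ is bounded, this gives
$$y(s+h_0)=y(s)+h_0\mathcal N^0(y(s),y(s),y(s))+o(h_0).$$
This is Euler's scheme for
$$\dot z=\mathcal N^0(z,z,z),\qquad z(0)=y(0).$$
On some interval $[0,2\delta]$ independent of $L$, the solution $z$ and its first three derivatives are bounded in $\mathcal B$. By the discrete Gronwall inequality, $\|y-z\|_{\mathcal B}\to0$ uniformly on this interval.

Section 6 used only the boundedness of $y$, the cubic estimates, (5.1), and the inequalities $\lambda^2\le L$ and $\lambda^4T\le L^2$. All of these hold here. So the solution exists on an event $\mathcal E_L$ of the required probability, and (6.4) holds.

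Expand $z$ to second order in $\tau$. The initial data are Gaussian, so the pair computation of §7 is exact, with $\tau^21_{p\cdot q=0}$ in place of $|\phi_1|^2$. Thus
$$\mathbb E[1_{\mathcal E_L}I_k]=n_0(k/L)+2\tau^2L^{2-2d}\sum_{p\cdot q=0}\big(n_1n_2n_3+nn_1n_3-nn_2n_3-nn_1n_2\big)+O(\tau^3)+o(1),$$
where the factors are the values of $n_0(\cdot/L)$ at the four legs.

For $d\ge3$ and $\Psi\in C_c^\infty(\mathbb R^{2d})$, the circle method [HB, BGHS1] gives
$$L^{2-2d}\sum_{p\cdot q=0}\Psi(p/L,q/L)\longrightarrow\frac{\zeta(d-1)}{\zeta(d)}\int\Psi\,\delta(p\cdot q)\,dp\,dq .$$
Our test functions form an equicontinuous family with common compact support, so the convergence is uniform in $k$. Since $\delta(p\cdot q)=2\delta(2p\cdot q)$, comparison with (1.2) proves the theorem. ∎
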